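# Hyperbolicity of Stochastic Burgers and Hamilton–Jacobi Equations, Uniformly in the Viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study convex Hamilton–Jacobi equations with white-in-time forcing on a torus of any dimension. The potential Burgers equation is the main example. Under a mild non-degeneracy condition on the noise, we prove that all solutions approach the stationary solution exponentially fast, with a rate and an integrable prefactor that depend neither on the initial data nor on the viscosity $\nu\in[0,1]$. In particular, the stationary solution is hyperbolic uniformly in $\nu>0$. For the one-dimensional Burgers equation with homogeneous forcing we find the inviscid limit of the entire Lyapunov spectrum: the $k$-th exponent tends to $-k\chi$, where $\chi>0$ is the Lyapunov exponent of the two-sided minimizer.

*AMS subject classifications.* Primary 60H15, 37H15; secondary 35F21, 37L55.
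*Key words and phrases.* Stochastic Burgers equation, cocycle, Lyapunov spectrum, vanishing viscosity.

## 1. Introduction

A stable manifold theorem reduces the dynamics near a stationary solution to the Lyapunov spectrum of the linearized equation. Mohammed, Zhang and Zhao ([M-Z-Z]) carried out this reduction for many semilinear stochastic equations, the Burgers equation among them. Their theorem is local, concerns a fixed viscosity, and takes hyperbolicity as a hypothesis. The Burgers equation, however, is studied chiefly as a model of turbulence, where the viscosity is small. One wants to know whether hyperbolicity survives in this limit, and what becomes of the spectrum.

We address these questions for the equation
$$d\phi+H(\nabla\phi)\,dt=\nu\Delta\phi\,dt+dW(t),\qquad x\in\mathbf T:=\mathbf R^d/\mathbf Z^d,\quad 0\le\nu\le1,\tag{1.1}$$
with $H$ uniformly convex. If $H(p)=|p|^2/2$, then $u=\nabla\phi$ solves the stochastic Burgers equation. The work has two parts:

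- A proof that all solutions of (1.1) synchronize exponentially fast, with constants independent of $\nu$ (Theorem 3.1). This holds in every dimension and does not use the Hopf–Cole transformation.
- The determination of the limit, as $\nu\to0$, of every Lyapunov exponent of the one-dimensional Burgers equation (Theorem 4.1).

For fixed $\nu>0$ and quadratic $H$, synchronization goes back to Sinai ([Sin]; see also [G-I-K-P], [Ro], [G-K]). It rests on a Doeblin condition which degenerates as $\nu\to0$. For $\nu=0$ and $d=1$, E, Khanin, Mazel and Sinai ([E-K-M-S]) constructed the stationary solution and proved that the two-sided minimizer is hyperbolic; exponential mixing was obtained in [B.3]. In higher dimensions, uniqueness of the stationary solution is proved in [I-K] and [D-S], while [K-Z] and [I-K-Z] prove hyperbolicity and exponential convergence for the inviscid equation with random kicks. To our knowledge, the only rates for random forcing known to be uniform in $\nu$ are algebraic, even when $d=1$ ([B.1], [B.2], [B-K]). A uniform exponential rate for deterministic periodic kicks is due to Khanin, Zhang and Zhang ([K-Z-Z]).

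The main new step is Theorem 2.1. Outside an event of exponentially small probability, the inviscid minimizer on $[0,T]$ remains a minimizer after quadratic wells around it have been subtracted from the Lagrangian during a positive fraction of the time. We prove this by inserting such wells into the noise and counting the disjoint events so produced. The resulting event does not involve $\nu$, and on it the viscous equation is treated deterministically.

Several ideas are borrowed. Adding a potential which vanishes on a minimizer is a device of Mañé (cf. [C-I]). Concavity of the minimal action in the noise is exploited in [I-K] and [K-Z]. The combination of weak KAM theory with a Markov contraction argument comes from [K-Z-Z], and we use Harris' theorem in the form given in [H-M]. Theorem 4.1 is a random counterpart of the harmonic approximation for Schrödinger operators ([Sim]), and its proof uses subharmonicity in the manner of [He].

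We close this section with the basic notions. Let $(\Omega,\mathcal F,\mathbb P)$ be the two-sided Wiener space of the noise, with shift $\theta(t,\omega)(s)=\omega(t+s)-\omega(t)$. Our state space is $C(\mathbf T)/\mathbf R$, normed by $\operatorname{osc}f=\max f-\min f$. Equation (1.1) is solved pathwise in Section 2. Its solution with initial datum $f$ defines a perfect cocycle $U_\nu(t,f,\omega)$ on this space.

**Definition 1.1.** A *stationary point* is a random element $Y_\nu$ of $C(\mathbf T)/\mathbf R$ such that a.s. $U_\nu(t,Y_\nu(\omega),\omega)=Y_\nu(\theta(t,\omega))$ for all $t\ge0$.

**Definition 1.2.** For $\nu>0$, let $D_\nu(t)$ be the solution operator on $L^2(\mathbf T)/\mathbf R$ of (1.1) linearized along $Y_\nu$. The *Lyapunov exponents* $\lambda_1(\nu)\ge\lambda_2(\nu)\ge\cdots$ are given by ([Ru])
$$\lambda_1(\nu)+\dots+\lambda_k(\nu)=\lim_{n\to\infty}\frac1n\log\|\wedge^kD_\nu(n)\|\quad\text{a.s.}$$
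The stationary point is *hyperbolic* if no exponent vanishes.

## 2. The cocycle and its minimizers

Throughout, $H$ is smooth and $\kappa^{-1}I\le D^2H\le\kappa I$ for some $\kappa\ge1$. Its Legendre transform $L$ obeys the same bounds. The noise $W$ is a Brownian motion in $E:=C^5(\mathbf T)$ with covariance Hilbert space $K\subset E$. We impose

**Condition (N).** There are $V,F_1,\dots,F_d\in K$ such that $V$ attains its minimum at exactly one point $x_*$, $D^2V(x_*)>0$, and $F=(F_1,\dots,F_d)$ has invertible derivative at $x_*$.

This holds if finitely many elements of $K$ embed $\mathbf T$ in a Euclidean space, as assumed in [I-K]: almost every linear combination of them will serve as $V$. The letters $c,C$ denote positive constants which depend only on $d$, $H$ and the law of $W$, unless indicated otherwise. Distance on $\mathbf T$ is written $|x-y|$.

*(a) The variational representation.*

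For $j\in\mathbf Z$ and $j\le t<j+1$, set
$$\xi(t)=W(j+1)-W(j),\qquad w(t)=W(t)-W(j)-(t-j)\xi(t).$$
The variables $N_j=1+\sup_{j\le t<j+1}(\|\xi(t)\|_E+\|w(t)\|_E)$ are i.i.d. with Gaussian tails. We write $\mathcal N(t)$ for any quantity of the form $C\sum_{|j-t|\le3}N_j^3$.

The function $\varphi=\phi-w$ equals $\phi$ at integer times, and (1.1) becomes
$$\partial_t\varphi+H(\nabla\varphi+\nabla w)=\nu\Delta(\varphi+w)+\xi .\tag{2.1}$$
For $\nu>0$, smooth data give global classical solutions ([L-S-U]). Introduce the Lagrangian and the action
$$\ell(t,x,v)=L(v)-v\cdot\nabla w(t,x)+\xi(t,x),\qquad \mathcal A_{s,t}(\sigma)=\int_s^t\ell(r,\sigma_r,\dot\sigma_r)\,dr .$$
For $\nu=0$ the solution is $\varphi(t,x)=\min_{\sigma_t=x}[\varphi(s,\sigma_s)+\mathcal A_{s,t}(\sigma)]$. In both cases the evolution preserves order and commutes with adding constants. It is therefore non-expansive for $\|\cdot\|_\infty$ and for $\operatorname{osc}$, and extends to continuous data.

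Fix $\omega$ and $\nu>0$. Let $B$ be an auxiliary Brownian motion, with expectation $\mathbf E$. A *controlled path* from $(t,x)$ is a process
$$X_r=x-\int_r^tv_{r'}\,dr'+\sqrt{2\nu}\,(B_r-B_t),\qquad r\le t,$$
whose velocity $v$ is bounded and adapted backward in time. It is a *characteristic* of $\varphi$ if $v_r=b(r,X_r)$, where $b=\nabla H(\nabla\varphi+\nabla w)$. Itô's formula gives
$$\varphi(t,x)\le\mathbf E\Big[\varphi(s,X_s)+\int_s^t(\ell+\nu\Delta w)(r,X_r,v_r)\,dr\Big],\tag{2.2}$$
with equality for characteristics. The linearized equation and its solution along characteristics are
$$\partial_tg+b\cdot\nabla g=\nu\Delta g,\qquad g(t,x)=\mathbf E\,g(s,X_s).\tag{2.3}$$

We shall also use Lagrangians $\ell-\Pi$, where $t\mapsto\Pi(t)\in E$ is piecewise continuous and $\|\Pi(t)\|_E\le1$. A curve is *$\Pi$-minimal* on an interval if it minimizes $\int(\ell-\Pi)$ there among curves with the same endpoints.

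**Lemma 2.1.**

*(i) If $\varphi$ solves (2.1) on $[t-1,t]$, then $|\nabla\varphi(t)|\le\mathcal N(t)$ and $D^2\varphi(t)\le\mathcal N(t)I$.*

*(ii) The viscous and inviscid solutions with the same smooth datum $f$ at time $j\in\mathbf Z$ differ on $[j,j+1]$ by at most $C\sqrt\nu\,(\|\nabla f\|_\infty+N_j^2)$.*

*(iii) A curve which is $\Pi$-minimal on an interval of length one has speed at most $CN^2$ there. Here $N$ is the largest $N_j$ for which $(j,j+1)$ meets the interval.*

*Proof.* (i) Let $\nu>0$, let $\varphi$ be classical, and define $N$ as in (iii). Put $G(r)=\|\nabla\varphi(r)\|_\infty+N^2$. Take $t-1\le s<s'\le t$, put $h=s'-s$, and let $X$ be the characteristic from $(s',x)$. Since $\ell\ge|v|^2/4\kappa-CN^2$, comparison with $v=0$ in (2.2) gives $\mathbf E\int_s^{s'}|v|^2\le CG(s)$.

Apply (2.2) to the path $X_r+h^{-1}(r-s)y$ from $(s',x+y)$. Equality holds at $y=0$, so the gradients in $y$ agree there. Since $|\ell_v|+|\ell_x|\le CN(1+|v|)$, we get
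$$G(s')\le CNh^{-1/2}G(s)^{1/2}.$$
Take $s$ midway between $t-1$ and $s'$. Then $M=\sup_r(r-t+1)G(r)$ satisfies $M\le CN\sqrt M$, so $M\le CN^2$. In particular $|v|\le CN^2$ on $[t-\frac12,t]$. Comparing second derivatives in $y$, with $s'=t$ and $h=\frac12$, gives $D^2\varphi(t)\le CN^3I$. Continuous data are handled by approximation, and $\nu=0$ by (ii).

(ii) Delete the Brownian term from a characteristic, or add it to an inviscid minimizer. The cost changes by at most $C\sqrt\nu\,(\|\nabla f\|_\infty+N_j\mathbf E\int(1+|v|))$. In both cases $\mathbf E\int|v|^2\le C(\operatorname{osc}f+N_j^2)$.

(iii) Comparison with a straight line gives $\int|\dot\sigma|^2\le CN^2$. By the Euler–Lagrange equation, the momentum $\nabla L(\dot\sigma)-\nabla w$ varies by at most $CN\int(1+|\dot\sigma|)\le CN^2$. ∎

*(b) Strict minimality.*

Condition (N) is open in $K$, and the image of $E^*$ is dense in $K$. We may therefore assume that $\langle V,\cdot\rangle_K$ and $\langle F_i,\cdot\rangle_K$ extend continuously to $E$. Take $x_*=0$. For $y$ near $0$ define
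$$V_y=V-DV(y)DF(y)^{-1}F\in K,\qquad \pi_y=V_y-V_y(y).$$
Then $\nabla\pi_y(y)=0$, and $V_y\to V$ in $E$ as $y\to0$. Fix a small ball $O$ about $0$ on which $D^2V\ge cI$, and such that
$$\pi_y(x)\ge c|x-y|^2,\qquad y\in O,\ x\in\mathbf T.\tag{2.4}$$
Choose $f_0\in C^\infty(\mathbf T)$ with $\nabla f_0=\nabla L(0)$ on $O$. After multiplying $V$ by a large constant, the function
$$\ell_*(x,v)=L(v)-L(0)-v\cdot\nabla f_0(x)+V(x)-V(0)$$
lies between two positive multiples of $|x|^2+|v|^2$.

Call $[j,j+1]$ *trapping* if $\|\xi-V\|_E+\|w\|_E\le\eta$ on its interior. These events are independent. They have a common probability $p>0$, because $t\mapsto tV$ is a Cameron–Martin path.

**Lemma 2.2.** *There are $R$, an integer $m\ge4$ and $\eta\in(0,1]$ with the following property. Suppose that $\|\Pi\|_E\le\eta$ and that all unit intervals in $[j-m,j+m+1]$ are trapping. Then, during $[j,j+1]$:*

*(i) the Hessian of $\ell-\Pi$ in $(x,v)$ lies between $cI$ and $CI$ on $O\times\{|v|\le R\}$;*

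*(ii) every curve which is $\Pi$-minimal on $[j-m,j+m+1]$ stays in $O$ and has speed at most $R$.*

*Proof.* Lemma 2.1(iii) provides $R$, independently of $m$ and $\eta$. Assertion (i) holds once $\eta$ is small.

Along curves of bounded speed, $\ell-\Pi$ differs from $\ell_*$ by a constant, a total derivative and $O(\eta)$. Let $j-m\le s\le j$ and $j+1\le t\le j+m+1$. Compare the minimal curve $\sigma$ with one that goes to $0$ in time $\frac12$, rests, and returns in time $\frac12$. This gives
$$\int_s^t(|\sigma|^2+|\dot\sigma|^2)\le C(|\sigma_s|^2+|\sigma_t|^2+m\eta).$$
If $m\eta\le1$, the integral over the whole interval is at most $C$. Hence $s,t$ can be chosen with $|\sigma_s|^2+|\sigma_t|^2\le C/m$. It follows that $|\sigma|^2\le C(m^{-1}+m\eta)$ on $[j,j+1]$. Take $m$ large and then $\eta$ small. ∎

Let $n$ be an integer, to be fixed later, and let $T\in\mathbf N$. Divide $[0,T]$ into consecutive *windows* $[a,a+n+2m+2]$, discarding the remainder. In each window mark the intervals
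$$I^-=[a+m,a+m+1],\qquad I^+=[a+m+n+1,a+m+n+2].$$
Their convex hull is the *core*. A window is *eligible* if all its unmarked unit intervals are trapping, and *trapping* if $I^\pm$ are trapping as well.

Let $\gamma=\gamma(W)$ minimize $\mathcal A_{0,T}$ with free endpoints, and put $\mathcal E(\sigma)=\mathcal A_{0,T}(\sigma)-\mathcal A_{0,T}(\gamma)$. Replacing $W$ by $W+h$, for a Cameron–Martin path $h$, adds $\int\dot h(t,\sigma_t)\,dt$ to the action between integer times. Thus the minimal action is concave along each Cameron–Martin line. By quasi-invariance and Fubini's theorem, it is a.s. differentiable in each of the directions $\dot h=F_i1_{[0,r]}$, $r$ rational. Consequently $F(\gamma_t)$ is the same for all minimizers. If some window is trapping, all minimizers agree on its core (shrink $O$ so that $F$ is injective on it). They then agree everywhere, by uniqueness for the Euler–Lagrange equation.

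For a trapping window, set $\Pi^\pm(\sigma)=\int_{I^\pm}\pi_{\gamma_t}(\sigma_t)\,dt$. Let $\epsilon$ be the reciprocal of an integer. Call the window

- *left-stable* if $\mathcal E(\sigma)\ge\epsilon\Pi^-(\sigma)$ for every $\sigma$ equal to $\gamma$ from time $\inf I^+$ on;
- *right-stable* if $\mathcal E(\sigma)\ge\epsilon\Pi^+(\sigma)$ for every $\sigma$ equal to $\gamma$ up to time $\sup I^-$.

**Lemma 2.3.** *Let $D$ be the event that the eligible windows form a prescribed set, and let $S$ be a subset of that set. Then*
$$\mathbb P(\text{every window in $S$ is trapping and not left-stable}\mid D)\le(C_0\epsilon)^{|S|},$$
*where $C_0$ does not depend on $n,\epsilon,T$. The same holds for right-stability.*

*Proof.* Assume $S\neq\emptyset$. By inner regularity, it suffices to bound $\mathbb P(A)$, where $A\subset D$ is a compact subset of the event in question on which the minimizer is unique. For $k\in\{0,\dots,\epsilon^{-1}-1\}^S$ define
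$$h_k(\gamma)(t)=\epsilon\sum_{i\in S}k_i\int_0^t1_{I_i^-}(r)V_{\gamma_r}\,dr,\qquad \Theta_k(W)=W+h_k(\gamma(W)).$$
The shift $h_k(\gamma)$ increases the action of any $\sigma$, relative to that of $\gamma$, by $\epsilon\sum k_i\Pi_i^-(\sigma)\ge0$. Hence $\gamma(W)$ is also the unique minimizer for $\Theta_k(W)$.

*The sets $\Theta_k(A)$ are disjoint.* Suppose that $\Theta_k(W)=\Theta_{k'}(W')$ with $k\ne k'$. Then $\gamma(W)=\gamma(W')$. Let $i$ be the earliest window at which $k$ and $k'$ differ, say $k_i>k_i'$. If $\sigma$ equals $\gamma$ from $\inf I_i^+$ on, the later windows do not contribute to $\mathcal E(\sigma)$. Therefore
$$\mathcal E^{W'}(\sigma)=\mathcal E^{W}(\sigma)+\epsilon(k_i-k_i')\Pi_i^-(\sigma)\ge\epsilon\Pi_i^-(\sigma).$$
So window $i$ is left-stable for $W'$, which contradicts $W'\in A$.

*Each set satisfies $\mathbb P(\Theta_kA)\ge e^{-C|S|}\mathbb P(A)$.* Take a finite $\delta$-net $W_1,\dots,W_M$ in $A$. For any noise path $W$, let $l(W)$ be the first index minimizing the $W$-action of $\gamma(W_l)$. Put $\Theta^\delta(W)=W+h_k(\gamma(W_{l(W)}))$. As before, $l(\Theta^\delta W)=l(W)$. Thus $\Theta^\delta$ is injective, and it is a fixed translation on each level set of $l$.

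The Cameron–Martin density of such a translation $h$ is $\exp(-\int\langle\dot h,dW\rangle_K-\frac12\int\|\dot h\|_K^2)$. On $A$ the intervals $I_i^-$, $i\in S$, are trapping, and $\gamma(W_l)$ has speed at most $R$ on them. Integration by parts shows that the density is at least $e^{-C|S|}$ on $A$. Hence $\mathbb P(\Theta^\delta A)\ge e^{-C|S|}\mathbb P(A)$.

For $W\in A$, the curve $\gamma(W_{l(W)})$ minimizes the $W$-action up to $O(\delta)$. By compactness and uniqueness of the minimizer, $\Theta_k$ is continuous on $A$ and $\Theta^\delta\to\Theta_k$ uniformly on $A$. So $\Theta^\delta A$ eventually lies in any given neighbourhood of the compact set $\Theta_kA$, and the claim follows.

The maps $\Theta_k$ preserve $D$. Summing over $k$ gives $\epsilon^{-|S|}e^{-C|S|}\mathbb P(A)\le\mathbb P(D)$. For right-stability, use the intervals $I_i^+$ and the latest window at which $k,k'$ differ. ∎

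**Theorem 2.1.** *For each $T\in\mathbf N$ there is an event $\Omega_T$ with $\mathbb P(\Omega_T)\ge1-Ce^{-cT}$ on which the following holds. There are a curve $\gamma$, a family $\mathcal G$ of at least $cT$ intervals $[j,j+1]\subset[3,T-3]$, and a function $\Pi\ge0$ with $\|\Pi(t)\|_E\le1$, such that:*

*(i) $\Pi(t,\gamma_t)=0$ for all $t$;*

*(ii) $\Pi(t,x)\ge c|x-\gamma_t|^2$ and $\mathcal N(t)\le C$ on every interval of $\mathcal G$;*

*(iii) $\gamma$ minimizes $\int_0^T(\ell-\Pi)$ among all curves.*

*Proof.* Condition on the set of eligible windows, and let $M$ be its size. With conditional probability at least $1-e^{-cM}$, at least $\frac34p^2M$ windows are trapping. By Lemma 2.3, the conditional probability that $\frac14p^2M$ or more trapping windows fail to be left-stable is at most $2^M(C_0\epsilon)^{p^2M/4}$. Fix $\epsilon$, independently of $n$, so that this is at most $2^{-M}$. The same bound holds on the right.

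Call a trapping window *stable* if it is both left-stable and right-stable. Since $M$ is binomial, there are at least $cT$ stable windows outside an event of probability $Ce^{-cT}$. These constants depend on $n$, which we now choose.

Let $\mathcal G$ cons{}ist of the marked intervals of the stable windows. Put $\Pi(t,\cdot)=\epsilon'\pi_{\gamma_t}$ on these intervals and $\Pi=0$ elsewhere, where $\epsilon'\le\epsilon/4$ is so small that $\|\Pi\|_E\le\eta$. Then (i) and (ii) hold.

To prove (iii), let $\sigma$ minimize $\int_0^T(\ell-\Pi)$. On the core of a stable window, Lemma 2.2 applies to both $\sigma$ and $\gamma$. Both curves solve the Euler–Lagrange equation of $\ell-\Pi$, because $\nabla\Pi(t,\gamma_t)=0$. Put $\delta=\sigma-\gamma$. Let $\vartheta$ equal $1$ between $I^-$ and $I^+$ and decrease linearly to $0$ across them. Test the difference of the two equations with $\vartheta^2\delta$. By Lemma 2.2(i),
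$$\int\vartheta^2(|\delta|^2+|\dot\delta|^2)\le C\int_{I^-\cup I^+}|\delta|^2\le C(\Pi^-(\sigma)+\Pi^+(\sigma)).$$
One of the $n$ unit intervals between $I^-$ and $I^+$ carries at most the fraction $1/n$ of the left side. Cut $\sigma$ there, by linear interpolation, into a curve passing from $\sigma$ to $\gamma$ and a curve passing from $\gamma$ to $\sigma$. The first-order terms in the action cancel. So the sum of the two values of $\mathcal E$ exceeds $\mathcal E(\sigma)$ by at most $Cn^{-1}(\Pi^-(\sigma)+\Pi^+(\sigma))$, with $C$ independent of $n$.

Cut in every stable window, and number these windows consecutively. The piece between the cuts $i$ and $i+1$ equals $\sigma$ on $I_i^+\cup I_{i+1}^-$. It is admissible both for right-stability of window $i$ and for left-stability of window $i+1$. Its value of $\mathcal E$ is thus at least $\frac\epsilon2(\Pi_i^+(\sigma)+\Pi_{i+1}^-(\sigma))$. The two extreme pieces satisfy the corresponding one-sided bounds. Summing,
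$$\mathcal E(\sigma)\ge\Big(\frac\epsilon2-\frac Cn\Big)\sum_i(\Pi_i^-(\sigma)+\Pi_i^+(\sigma)).$$
For $n\ge4C/\epsilon$ this gives $\mathcal E(\sigma)\ge\int_0^T\Pi(t,\sigma_t)\,dt$, which is (iii). ∎

## 3. Exponential stability uniformly in the viscosity

Shrink $\Omega_T$ so that also $\sum_{j=-3}^{T+3}N_j\le CT$ on it. Its probability still obeys the bound in Theorem 2.1. Until Theorem 3.1, we fix a large $T$, a point $\omega\in\Omega_T$, a viscosity $0<\nu\le1$, and an arbitrary classical solution $\varphi$ of (2.1) on $[1,T]$.

For $2\le t\le T-2$ define
$$\psi(t,x)=-\min_{\sigma_t=x}\int_t^T(\ell-\Pi).$$
Shifting minimizers as in Lemma 2.1 shows that $\psi$ is Lipschitz, with $|\nabla\psi|\le\mathcal N$ and $D^2\psi\ge-\mathcal NI$. Dynamic programming gives
$$\partial_t\psi+v\cdot\nabla\psi\le\ell-\Pi\quad\text{a.e., for every }v.$$
By Theorem 2.1, $\psi(t,\gamma_t)-\psi(s,\gamma_s)=\mathcal A_{s,t}(\gamma)$. Put
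$$Q=\varphi-\psi,\qquad \mathcal V(t,x)=Q(t,x)-\min Q(t,\cdot),\qquad z(t)=\mathcal V(t,\gamma_t).$$

**Lemma 3.1.** *If $X$ is the characteristic from $(t,x)$ and $2\le s\le t\le T-2$, then*
$$\mathbf E\,\mathcal V(s,X_s)+\mathbf E\int_s^t\Pi(r,X_r)\,dr\le\mathcal V(t,x)+z(s)-z(t)+\nu\int_s^t\mathcal N.\tag{3.1}$$
*Moreover, there is a constant $\rho\in(0,1)$ such that, for $[s,t]\in\mathcal G$,*
$$z(t)\le\rho z(s)+C\nu,\qquad \mathbf E\,\mathcal V(s,X_s)\le\rho\mathcal V(t,x)+C(z(s)+\nu).\tag{3.2}$$

*Proof.* Apply Itô's formula to a mollification of $\psi$, use $\Delta\psi\ge-\mathcal N$, and subtract from the equality case of (2.2). In the limit,
$$\mathbf E\,Q(s,X_s)+\mathbf E\int_s^t\Pi\le Q(t,x)+\nu\int_s^t\mathcal N.$$
By (2.1), $\frac d{dr}\varphi(r,\gamma_r)\le\ell(r,\gamma_r,\dot\gamma_r)+\nu\Delta(\varphi+w)$. Lemma 2.1(i) therefore gives $Q(t,\gamma_t)\le Q(s,\gamma_s)+\nu\int_s^t\mathcal N$. These two inequalities yield (3.1). Choosing $x$ with $\mathcal V(t,x)=0$, we see that
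$$z(t)\le z(s)+\nu\int_s^t\mathcal N.\tag{3.3}$$

Now let $r\in[s,t]\in\mathcal G$. The function $\mathcal V(r,\cdot)$ is non-negative and $D^2\mathcal V\le CI$, so its square root is $C$-Lipschitz. Hence
$$\mathcal V(r,y)\le2z(r)+C\Pi(r,y),\qquad z(r)\le2\mathcal V(r,y)+C\Pi(r,y).\tag{3.4}$$

Take $x$ with $\mathcal V(t,x)=0$. By (3.1) and (3.3), both $\mathbf E\mathcal V(r,X_r)$ and $\mathbf E\int_s^t\Pi$ are at most $z(s)-z(t)+C\nu$. Integrating the second inequality in (3.4) along $X$ gives $z(t)\le C(z(s)-z(t))+C\nu$. This is the first claim in (3.2).

For general $x$, the Markov property, (3.1) on $[s,r]$ and (3.4) give
$$\mathbf E\mathcal V(s,X_s)\le C\,\mathbf E\Pi(r,X_r)+3z(s)+C\nu .$$
Integrate in $r$ and use (3.1) again. Then $\mathbf E\mathcal V(s,X_s)\le C[\mathcal V(t,x)-\mathbf E\mathcal V(s,X_s)]+C(z(s)+\nu)$, which is the second claim. ∎

**Lemma 3.2.** *Let $[s,t]\in\mathcal G$, and let $X,X'$ be the characteristics from $(t,x),(t,y)$. Put $\Xi=\mathcal V(t,x)+\mathcal V(t,y)+z(s)+\nu$. Then $X_s$ and $X'_s$ can be coupled so as to coincide with probability at least $\frac12e^{-C\Xi/\nu}$.*

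*Proof.* For $r\in[s,t]$, let $q$ be a subgradient of $\psi(r,\cdot)$ at $\gamma_r$. The function
$$h\mapsto\varphi(r,\gamma_r+h)-\min Q(r,\cdot)-\psi(r,\gamma_r)-q\cdot h+C|h|^2$$
is non-negative on $\mathbf R^d$, has Hessian at most $CI$, and equals $z(r)$ at $0$. Its gradient is therefore bounded by $C(\sqrt{z(r)}+|h|)$. Hence
$$|b(r,x_1)-b(r,x_2)|\le C\big(\sqrt{z(r)}+|x_1-\gamma_r|+|x_2-\gamma_r|\big).\tag{3.5}$$

Drive $X,X'$ by the same $B$, and let $\delta$ be the continuous lift of $X-X'$ with $|\delta_t|=|x-y|$. By (3.1), Theorem 2.1(ii) and (3.5),
$$\mathbf E\int_s^t(|X-\gamma|^2+|X'-\gamma|^2+|\dot\delta|^2)\le C\Xi .$$
Since $|x-y|\le\int_s^t(|X-X'|+|\dot\delta|)$, we also have $\mathbf E\sup|\delta|^2\le C\Xi$.

The controlled path $\tilde X_r=X_r-(t-r)\delta_r$ starts from $(t,x)$ and ends at $X_s'$. By (3.5), its velocity $\tilde v$ satisfies $\mathbf E\int_s^t|\tilde v_r-b(r,\tilde X_r)|^2\le C\Xi$. By Girsanov's theorem, the entropy of the law of $X_s'$ relative to that of $X_s$ is at most $C\Xi/\nu$. Finally, two probability measures at relative entropy $h$ have common mass at least $\frac12e^{-h}$ ([T], Lemma 2.6). ∎

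**Proposition 3.3.** *On $\Omega_T$, the following hold for all $0<\nu\le1$, all classical solutions $\varphi,\varphi'$ on $[1,T]$, and all solutions $g$ of (2.3):*
$$\operatorname{osc}(\varphi'-\varphi)(T)\le C(e^{-cT}+\sqrt\nu),\tag{3.6}$$
$$\operatorname{osc}g(T)\le C\nu^{-C}e^{-cT}\operatorname{osc}g(1).\tag{3.7}$$

*Proof.* Let $t_1<\dots<t_M$, with $M\ge cT$, be the right endpoints of the intervals of $\mathcal G$. Write $z_i=z(t_i)$ and $\mathcal V_i=\mathcal V(t_i,\cdot)$; both are at most $C$. Put $\beta_i=\int_{t_i}^{t_{i+1}}\mathcal N$. For $i<i'$, let $P_{i,i'}(x,\cdot)$ be the law at time $t_i$ of the characteristic from $(t_{i'},x)$. Lemma 3.1 gives
$$z_{i+1}\le\rho z_i+C\nu\beta_i,\qquad P_{i,i+1}\mathcal V_i\le\rho\mathcal V_{i+1}+C(z_i+\nu\beta_i).$$

Call an index $i\ge2$ *regular* if $\beta_l\le\beta_*\rho^{-|l-i|/2}$ for all $l$. An index $l$ with $\beta_l>\beta_*$ spoils at most $C(\beta_l/\beta_*)^{1/3}$ indices, and $\sum\beta_l^{1/3}\le C\sum N_j\le CT$. For a large constant $\beta_*$, at least $0.9M$ indices are thus regular. Iterating the two recursions gives, for regular $i$ and all $i'>i$,
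$$z(t_i-1)\le C(\rho^i+\nu),\qquad P_{i,i'}\mathcal V_i\le\rho^{i'-i}\mathcal V_{i'}+C(\rho^i+\nu).\tag{3.8}$$

To prove (3.6), choose a regular $i\in[M/3,2M/3]$. Let $X$ be a characteristic of any solution, started at time $T$. By (3.8) with $i'=M$, and by (3.1),
$$\mathbf E\int_{t_i-1}^{t_i}|X_r-\gamma_r|^2\,dr\le C(\rho^{M/3}+\nu).$$
The curve $\gamma$ does not depend on the solution. Put $\delta=\varphi'-\varphi$. Let $X$ be the characteristic of $\varphi$ from $(T,x)$, and $X'$ that of $\varphi'$ from $(T,y)$. For $r\in[t_i-1,t_i]$, (2.2) gives
$$\delta(T,x)-\delta(T,y)\le\mathbf E\delta(r,X_r)-\mathbf E\delta(r,X_r')\le C\,\mathbf E(|X_r-\gamma_r|+|X'_r-\gamma_r|).$$
Integration in $r$ proves (3.6).

To prove (3.7), let $i<i'$ be regular, with $\rho^i\le\nu$. Then $P_{i,i'}\mathcal V_i\le\rho\mathcal V_{i'}+C_1\nu$. Put $u=(\mathcal V_{i'}(x)+\mathcal V_{i'}(y))/\nu$ and $u_0=4C_1/(1-\rho)$. By Lemma 3.2 and (3.8), if $u\le u_0$ then $P_{i,i'}(x,\cdot)$ and $P_{i,i'}(y,\cdot)$ have common mass at least a constant $\alpha_0>0$. Following [H-M], define
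$$d_i(x,y)=1_{x\ne y}\big[1+\tau(\mathcal V_i(x)+\mathcal V_i(y))/\nu\big],\qquad \tau=\alpha_0/4C_1 .$$
Under a maximal coupling, the mean of $d_i$ is at most $1-\alpha_01_{u\le u_0}+\tau(\rho u+2C_1)$. This is at most $1-\frac12\alpha_0+\tau\rho u$ if $u\le u_0$, and at most $1+\frac12(1+\rho)\tau u$ otherwise. For $x\neq y$, both bounds are at most $\bar\rho\,d_{i'}(x,y)$, with a constant $\bar\rho<1$.

There are at least $M/2-C\log(2/\nu)$ consecutive steps of this kind. Since $1_{x\ne y}\le d_i\le C/\nu$, (3.7) follows from (2.3). ∎

**Theorem 3.1.** *Assume Condition (N). There are a constant $c>0$ and an integrable random variable $\Gamma$ such that the following hold.*

*(i) Almost surely, for all $t\ge1$, all $\nu\in[0,1]$ and all $f,f'\in C(\mathbf T)$,*
$$\operatorname{osc}\big[U_\nu(t,f,\omega)-U_\nu(t,f',\omega)\big]\le\Gamma(\omega)e^{-ct}.$$

*(ii) For each $\nu\in[0,1]$ there is an a.s. unique stationary point $Y_\nu$. It is a function of the past of the noise.*

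*(iii) For all $0<\nu\le1$ we have $\lambda_1(\nu)\le-c$. In particular, $Y_\nu$ is hyperbolic.*

*(iv) For all $t\ge1$, $\nu\in[0,1]$ and $f\in C(\mathbf T)$,*
$$\mathbb E\,\|\nabla U_\nu(t,f,\cdot)-\nabla Y_\nu(\theta(t,\cdot))\|_{L^2}\le Ce^{-ct}.$$

*(v) For $0<\nu\le1$ we have $\mathbb E\operatorname{osc}(Y_\nu-Y_0)\le C\sqrt\nu\log(2/\nu)$.*

*Proof.* Let $\nu>0$, and let the data be smooth. Join the two solutions at time $1$ by a segment. The derivative of the solution along this segment solves (2.3). By (3.7) and Lemma 2.1(i), the oscillation in (i) at time $T$ is at most $C\nu^{-C}e^{-cT}\mathcal N(1)$ on $\Omega_T$, and there $\mathcal N(1)\le CT^3$. Use this bound when $\nu^{C}\ge e^{-cT/2}$, and use (3.6) otherwise. We get the bound $Ce^{-c_1T}$ on $\Omega_T$ for all $\nu>0$. It extends to $\nu=0$ by Lemma 2.1(ii), and to continuous data by density.

The oscillation is non-increasing in time, and at most $\mathcal N(1)$ for $t\ge1$. So (i) holds with
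$$\Gamma=\sum_{T\ge1}e^{c(T+1)}\big(Ce^{-c_1T}+\mathcal N(1)1_{\Omega\setminus\Omega_T}\big),$$
where $\Omega_T=\emptyset$ for small $T$. This is integrable when $c$ is small.

The ranges of $U_\nu(T,\cdot,\theta(-T,\omega))$ decrease with $T$, and by (i) their diameters tend to $0$ a.s. Their closures shrink to a point $Y_\nu(\omega)$, which proves (ii).

Almost every $\omega$ lies in $\Omega_T$ for all large $T$, and $D_\nu(1)$ maps $L^2$ boundedly into $C(\mathbf T)$. Hence (3.7) implies (iii).

If $\delta$ is the difference of two solutions at time $t\ge1$, semi-concavity bounds the total mass of $\Delta\delta$ by $\mathcal N(t)$. Thus $\|\nabla\delta\|_{L^2}^2\le\mathcal N(t)\operatorname{osc}\delta$, and (iv) follows after decreasing $c$.

Finally, start both equations from $0$ at time $-T$ and apply Lemma 2.1(ii) on each unit interval. With (i), this gives $\mathbb E\operatorname{osc}(Y_\nu-Y_0)\le C(\sqrt\nu\,T+e^{-cT})$. Take $T$ of order $\log(2/\nu)$. ∎

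**Remark.** By (i), the stable manifold of $Y_\nu$ is the whole state space. Assertion (iv) says that the Burgers velocity field mixes exponentially fast in the Wasserstein distance of $L^2$, uniformly in the viscosity.

## 4. The Lyapunov spectrum of the Burgers equation: vanishing viscosity

In this section $d=1$, $H(p)=p^2/2$, and the noise is spatially homogeneous:
$$W(t,x)=\sum_{l\ge1}a_l\big[W_l(t)\cos2\pi lx+W_l'(t)\sin2\pi lx\big],\qquad \sum l^5|a_l|<\infty .\tag{4.1}$$
Here $W_l,W'_l$ are independent standard Brownian motions. We assume that $\gcd\{l:a_l\ne0\}=1$. Condition (N) then holds, with $-V$ a finite sum of cosines.

*(a) The two-sided minimizer.*

Let $\psi^-$ be the inviscid solution of (2.1) on $\mathbf R\times\mathbf T$ given by $Y_0$. Applying Theorem 3.1 to the time-reversed noise, we also obtain $\psi^+$ with
$$\psi^+(s,x)=\max_{\sigma_s=x}[\psi^+(t,\sigma_t)-\mathcal A_{s,t}(\sigma)],\qquad s<t .$$
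Both functions are locally Lipschitz and satisfy $\psi_t+\frac12(\psi_x+w_x)^2=\xi$ a.e. Moreover $|\psi^\pm_x|\le\mathcal N$, $\psi^-_{xx}\le\mathcal N$ and $\psi^+_{xx}\ge-\mathcal N$. From now on $Q=\psi^--\psi^+$. By dynamic programming, $\min Q(t,\cdot)$ does not depend on $t$. We normalize it to be $0$. For $j\in\mathbf Z$ put
$$\mathcal E_j(\sigma)=\psi^-(j,\sigma_j)+\mathcal A_{j,j+1}(\sigma)-\psi^+(j+1,\sigma_{j+1})\ge0 .$$

**Lemma 4.1.** *Almost surely, $Q(t,\cdot)$ has a unique zero $\gamma_t$ for each $t$, and $\gamma$ minimizes the action on every interval. There is a stationary sequence $c_j>0$ with the following property. If $\sigma^n$ are extremals, $h_n\to0$, and $(\sigma^n-\gamma)/h_n$ converges to a Jacobi field $J$, then*
$$\liminf_nh_n^{-2}\mathcal E_j(\sigma^n)\ge c_j(J_j^2+\dot J_j^2).\tag{4.2}$$

*Proof.* Consider the countably many functionals $o(\sigma)=\int_j^rF(\sigma_t)\,dt$, where $r\in(j,j+1)$ is rational and $F$ is a sine or cosine present in (4.1). Up to additive constants, $\psi^-(j,\cdot)$ and $\psi^+(j+1,\cdot)$ are independent of the noise in $[j,j+1]$. A concave function has a second-order expansion almost everywhere. So, as in Section 2(b), the concave Lipschitz function $a\mapsto\min(\mathcal E_j+ao)$ a.s. has such an expansion at $0$. It is therefore bounded below by $a\bar o-M_oa^2$ for all $a$, for some $\bar o$ and $0<M_o<\infty$. Optimizing in $a$ gives
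$$\mathcal E_j(\sigma)\ge|o(\sigma)-\bar o|^2/4M_o .$$
The functions $F$ separate points, so $\mathcal E_j$ has a unique minimizer. This gives the first assertion. The functions $F'$ have no common zero, so the derivatives of the functionals $o$ at $\gamma$ separate Jacobi fields. The space of Jacobi fields is two-dimensional, and (4.2) follows. ∎

Put $p_t=\dot\gamma_t-w_x(t,\gamma_t)$. The Euler–Lagrange equation reads $\dot p=\xi_x-\dot\gamma w_{xx}$. With $A_t=w_{xx}(t,\gamma_t)$ and $G_t=(\xi_{xx}-\dot\gamma_tw_{xxx})(t,\gamma_t)$, its linearization is
$$\dot J=P+AJ,\qquad \dot P=GJ-A\dot J.\tag{4.3}$$
At integer times this is a cocycle of matrices with determinant one and integrable norm. Denote its Lyapunov exponents by $\pm\chi$, with $\chi\ge0$. Put also $\alpha=\mathbb E\mathcal A_{0,1}(\gamma)$.

*(b) Asymptotics of the exponents.*

The substitution $Z=e^{-\varphi/2\nu}$ turns (2.1) into
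$$Z_t=\nu\Big(\partial_x-\frac{w_x}{2\nu}\Big)^2Z-\frac{\xi}{2\nu}Z.\tag{4.4}$$
Let $\Phi(t)$ be the solution operator on $L^2(\mathbf T)$, and let $\Lambda_k=\lim n^{-1}\log\|\wedge^k\Phi(n)\|$.

Solutions of (2.3) are quotients of solutions of (4.4) by the positive solution corresponding to $Y_\nu$. The logarithm of the latter has oscillation at most $\mathcal N/\nu$. The top exponent of (2.3) is $0$, by the maximum principle, and it is removed on passing to the quotient by constants. Hence
$$\lambda_k(\nu)=\Lambda_{k+1}-\Lambda_k-\Lambda_1\tag{4.5}$$
whenever these numbers are finite.

**Lemma 4.2.** *For every $k\ge1$, $\ \liminf_{\nu\to0}(\Lambda_k+k\alpha/2\nu)\ge-k^2\chi/2$.*

*Proof. Step 1: change of boundary condition.* Let $\Phi^\zeta$ be obtained by replacing $\partial_x$ with $\partial_x+\zeta$ in (4.4), where $\zeta\in\mathbf C$. The operator $\Phi^\zeta(n)$ is entire in $\zeta$. So $h(\zeta)=\mathbb E\log\|\wedge^k\Phi^\zeta(n)\|$ is subharmonic, or identically $-\infty$. It is $2\pi i$-periodic and invariant under conjugation.

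Adding a real number $a$ to $\zeta$ adds the drift $2\nu a\partial_x$ and the constant $\nu(a^2+2a\zeta)$ to $\nu(\partial_x+\zeta)^2$. The drift is removed in a moving frame, and this does not change the law of the noise (4.1). Thus $h(a+ib)=h(ib)+nk\nu a^2$.

Let $\zeta_0=i\pi(k-1)$. It follows that $b\mapsto h(\zeta_0+ib)+nk\nu b^2$ is convex and even, whence $h(0)\ge h(\zeta_0)-nk\nu\pi^2$. It therefore suffices to prove the lemma for (4.4) with the boundary condition $Z(x+1)=(-1)^{k-1}Z(x)$.

*Step 2: restriction to a tube.* Regard an element of the $k$-th exterior power as an antisymmetric function of $k$ variables. It vanishes on the boundary of $\{x_1<\dots<x_k<x_1+1\}$. With our boundary condition, it is invariant under $(x_1,\dots,x_k)\mapsto(x_2,\dots,x_k,x_1+1)$. By the maximum principle, $\wedge^k\Phi$ preserves positivity on this region, and dominates the Dirichlet evolution in any moving subregion.

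Put $x=\gamma_t+\sqrt{2\nu}\,y$ and
$$Z=f\exp\big\{-[\mathcal A_{0,t}(\gamma)+p_t(x-\gamma_t)]/2\nu\big\}.$$
Using the Euler–Lagrange equation, (4.4) becomes
$$f_t=\tfrac12(\partial_y-A^\nu)^2f-G^\nu f.\tag{4.6}$$
Here $A^\nu=[w_x(t,x)-w_x(t,\gamma_t)]/\sqrt{2\nu}$, and $2\nu G^\nu$ is $\xi-\dot\gamma_tw_x$ minus its first-order Taylor polynomial at $\gamma_t$. Thus
$$|A^\nu|\le\mathcal N|y|,\qquad|A_y^\nu|\le\mathcal N,\qquad|G^\nu|\le\mathcal Ny^2.\tag{4.7}$$
As $\nu\to0$, we have $A^\nu\to A_ty$, $A^\nu_y\to A_t$ and $G^\nu\to\frac12G_ty^2$, locally uniformly in $y$.

Let $\mathcal C=\prod_{i=1}^k[2i,2i+1]$. Evolve $1_{\mathcal C}$ for time $n$ by (4.6) in each variable, with Dirichlet conditions on the boundary of $\{y_1<\dots<y_k,\ |y_i|<(8\nu)^{-1/2}\}$. Let $m_n^\nu$ be the minimum of the result over $\mathcal C$. Iteration and the ergodic theorem give
$$\Lambda_k+k\alpha/2\nu\ge n^{-1}\mathbb E\log m_n^\nu .\tag{4.8}$$

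The Feynman–Kac formula expresses this evolution through $k$ killed Brownian motions. Each carries the weight $\exp\{-\int A^\nu dy-\int(\frac12A_y^\nu+G^\nu)\,dt\}$. Restrict them to $|y_i|\le2k+2$, and use Jensen's inequality and (4.7). This gives $\log m_n^\nu\ge-C(n,k)\sup_{[0,n]}\mathcal N$ for small $\nu$. Applying Fatou's lemma first to the Brownian motions and then to the noise, we obtain
$$\liminf_{\nu\to0}\mathbb E\log m_n^\nu\ge\mathbb E\log m_n^0 ,$$
where $m_n^0$ is defined by the limiting coefficients on $\{y_1<\dots<y_k\}$.

*Step 3: the quadratic model.* The curve $\gamma$ minimizes on every interval, so it has no conjugate points. Thus the solution of (4.3) with $J_0=0$, $P_0=1$ has $J_t>0$ for $t>0$. The limit of (4.6) has the Gaussian kernel
$$(2\pi J_n)^{-1/2}\exp\{-s_0y^2-s_ny'^2+yy'/J_n\}.$$
The exponent is minus the least value of $\int_0^n(\frac12\dot y^2-Ay\dot y+\frac12Gy^2)$ over paths from $y$ to $y'$. Test paths supported within unit time of an endpoint give $s_0\le\mathcal N(0)$ and $s_n\le\mathcal N(n)$.

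By the Karlin–McGregor formula ([K-M]), the Dirichlet kernel on $\{y_1<\dots<y_k\}$ is the determinant of these kernels. For $y,y'\in\mathcal C$, every term in the Cauchy–Binet expansion of $\det[e^{y_iy_j'/J_n}]$ is non-negative. The first term is at least $c(k)J_n^{-k(k-1)/2}$. Hence
$$\mathbb E\log m_n^0\ge-\tfrac12k^2\,\mathbb E\log J_n-C(k).$$
Since $\limsup n^{-1}\mathbb E\log J_n\le\chi$, the lemma follows from (4.8). ∎

**Lemma 4.3.** *Let $\psi$ be locally Lipschitz, with $\psi^+\le\psi\le\psi^-$ and*
$$\psi_t+\tfrac12(\psi_x+w_x)^2\le\xi-\Pi\quad\text{a.e.},$$
*where $\Pi\ge0$ is stationary under integer shifts. Let $e_1(t)\le e_2(t)\le\cdots$ be the eigenvalues of $-\nu\partial_x^2+\Pi(t,\cdot)/2\nu$ on $\mathbf T$. Then*
$$\Lambda_k+k\alpha/2\nu\le-\mathbb E\int_0^1(e_1+\dots+e_k)\,dt .$$

*Proof.* If $Z$ solves (4.4), then $f=e^{\psi/2\nu}Z$ satisfies
$$\frac12\frac d{dt}\int f^2=-\nu\int f_x^2-\frac1{2\nu}\int\big[\xi-\psi_t-\tfrac12(\psi_x+w_x)^2\big]f^2 .$$
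Polarization and the min-max principle give $\frac d{dt}\log\|f_1\wedge\dots\wedge f_k\|\le-(e_1+\dots+e_k)$. Also $\psi(n,\cdot)/n\to\alpha$ uniformly, since $\psi^\pm$ increase along $\gamma$ by its action. Apply the ergodic theorem. ∎

**Lemma 4.4.** *We have $\chi>0$. There is a process $q_t\ge0$ with $\mathbb E\int_0^1q_t\,dt=2\chi$ such that, for each $t$,*
$$Q_x(t,x)=(q_t+o(1))(x-\gamma_t)$$
*as $x\to\gamma_t$ through points where $\psi^\pm(t,\cdot)$ are differentiable.*

*Proof.* Lemma 4.3 with $\Pi=0$ gives $\Lambda_1\le-\alpha/2\nu$. By (4.5) and Lemma 4.2, $\liminf_{\nu\to0}\lambda_1(\nu)\ge-2\chi$. Theorem 3.1(iii) now forces $\chi>0$. Let $(J^u,P^u)$ and $(J^s,P^s)$ span the unstable and stable Oseledec lines of (4.3).

The semi-concave function $\psi^-(t,\cdot)$ touches the semi-convex function $\psi^+(t,\cdot)$ from above at $\gamma_t$. As in the proof of (3.5),
$$|\psi^\pm_x(t,x)-p_t|\le\mathcal N|x-\gamma_t|,\qquad Q(t,x)\le\mathcal N|x-\gamma_t|^2 .$$
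Let $h_n=x_n-\gamma_t\to0$. Let $\sigma^n$ be the backward minimizer for $\psi^-$ from $(t,x_n)$; its momentum at time $t$ is $\psi_x^-(t,x_n)$. Along a subsequence, $(\sigma^n-\gamma)/h_n$ tends to a Jacobi field with $J_t=1$ and $|P_t|\le\mathcal N(t)$.

The function $Q$ is non-decreasing along $\sigma^n$. So for $j+1\le t$,
$$\mathcal E_j(\sigma^n)=Q(j+1,\sigma^n_{j+1})\le\mathcal N(t)h_n^2 .$$
By (4.2) and recurrence, $(J_j,P_j)$ is bounded along a sequence $j\to-\infty$. It therefore lies on the unstable line. This identifies every subsequential limit, and shows that $J^u_t\neq0$ and
$$\psi_x^-(t,x)-p_t=(P_t^u/J_t^u+o(1))(x-\gamma_t).$$
Likewise $\psi^+_x$ has slope $P^s_t/J^s_t$ at $\gamma_t$. By (4.3), $q=\frac d{dt}\log|J^u/J^s|$. Since $|P|\le\mathcal N|J|$ on both lines, the mean of $q$ is $2\chi$. ∎

**Theorem 4.1.** *Consider the one-dimensional Burgers equation with noise (4.1), where $\gcd\{l:a_l\ne0\}=1$. Let $\chi$ be the upper Lyapunov exponent of the two-sided minimizer. Then $\chi>0$, and*
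$$\lim_{\nu\to0}\lambda_k(\nu)=-k\chi\qquad\text{for every }k\ge1 .$$

*Proof.* We first construct a subsolution which is strict away from $\gamma$. For $\tau>0$ put
$$\psi^\tau(t,x)=\min_{\sigma_t=x}[\psi^+(t-\tau,\sigma_{t-\tau})+\mathcal A_{t-\tau,t}(\sigma)],\qquad \bar\psi=\int_0^\infty e^{-\tau}\psi^\tau\,d\tau .$$
Then $\psi^+\le\psi^\tau\le\psi^-$, with equality on $\gamma$. By Theorem 3.1(i), $\psi^\tau\to\psi^-$ as $\tau\to\infty$. Thus the continuous function $\bar\psi-\psi^+$ is positive off $\gamma$.

The function $\psi^\tau$ is locally Lipschitz in $(\tau,t,x)$, with constants growing at most polynomially in $\tau$. It satisfies $(\partial_t+\partial_\tau)\psi^\tau+\frac12(\psi_x^\tau+w_x)^2\le\xi$ a.e. Jensen's inequality and integration by parts in $\tau$ give
$$\bar\psi_t+\tfrac12(\bar\psi_x+w_x)^2\le\xi-(\bar\psi-\psi^+).$$
Consequently, for $0<\delta<1$, Lemma 4.3 applies to
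$$\psi=\tfrac{1-\delta}2(\psi^-+\psi^+)+\delta\bar\psi,\qquad \Pi=\tfrac{1-\delta}8Q_x^2+\delta(\bar\psi-\psi^+).$$

Fix $t$. The potential $\Pi(t,\cdot)$ is bounded away from $0$ outside each neighbourhood of $\gamma_t$. By Lemma 4.4, near $\gamma_t$ it is at least $(\frac{1-\delta}8q_t^2-o(1))(x-\gamma_t)^2$. The operator $-\nu\partial_x^2+a^2x^2/4\nu$ on $\mathbf R$ has eigenvalues $(i-\frac12)a$, $i\geq1$. Neumann bracketing on a small interval about $\gamma_t$, followed by rescaling by $\sqrt\nu$, therefore gives
$$\liminf_{\nu\to0}e_i(t)\ge\big(i-\tfrac12\big)\sqrt{1-\delta}\;\frac{q_t}2 .$$
Use Lemmas 4.3 and 4.4 and Fatou's lemma, and let $\delta\to0$. Together with Lemma 4.2, this yields
$$\Lambda_k=-\frac{k\alpha}{2\nu}-\frac{k^2\chi}2+o(1).$$
The theorem follows from (4.5). ∎

**Remarks.**

(i) The arithmetic hypothesis cannot be dropped. If $\gcd\{l:a_l\ne0\}=l_0>1$, then $\Phi$ preserves the functions with frequencies in $1+l_0\mathbf Z$. Step 1 of Lemma 4.2, applied with $k=1$ on the circle of length $1/l_0$, shows that their top exponent is at least $\Lambda_1-4\pi^2\nu$. Hence $\lambda_1(\nu)\ge-4\pi^2\nu$. So for the noise (4.1), hyperbolicity is uniform in $\nu$ if and only if the greatest common divisor is $1$.

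(ii) For $d\ge2$ we expect the exponents to converge to the numbers $-(n_1\chi_1+\dots+n_d\chi_d)$, where $n\ne0$ runs over vectors of non-negative integers and the $\chi_i$ are the positive exponents of the minimizer. We have not proved this: the positivity used in Lemma 4.2 is special to $d=1$.
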